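\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\pp{\mathfrak{p}}
\def\bl{{\boldsymbol\lambda}}
\def\bm{{\boldsymbol\mu}}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{On Kac's Positivity Conjecture for Valued Quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}
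\maketitle

\section{Introduction and Main Results}

Kac \cite{kac} showed that the absolutely indecomposable representations of a quiver over $\FF_q$ with a given dimension vector are counted by a polynomial in $q$, and he conjectured that its coefficients are nonnegative. This was proved by Crawley-Boevey and Van den Bergh \cite{cbvdb} for indivisible dimension vectors and by Hausel, Letellier and Rodriguez-Villegas \cite{hlv} in general. Kac's description of the dimension vectors of indecomposables extends to valued quivers, which account for all symmetrizable Cartan matrices (see \cite{dx,hub}), but there positivity can fail. In this paper we prove that it holds when the valuations divide one another.

A \emph{valued quiver} is a finite quiver $Q$ without loops, with vertex set $I$, together with positive integers $d_i$, $i\in I$, called \emph{valuations}. Multiple arrows and oriented cycles are allowed. We use the representations of Dlab and Ringel \cite{dr} in the concrete form given in \cite{rup}. Thus we put $K_i=\FF_{q^{d_i}}\subset\overline{\FF}_q$, and a representation $V$ consists of finite-dimensional $K_i$-spaces $V_i$ and a $(K_i\cap K_j)$-linear map $V_i\to V_j$ for each arrow $i\to j$. Morphisms are $K_i$-linear at each vertex $i$, and the dimension vector is $[V]=(\dim_{K_i}V_i)_{i\in I}$. If $V$ is indecomposable, the residue field of $\End(V)$ is $\FF_{q^{\varepsilon(V)}}$ for some $\varepsilon(V)\ge1$, and $V$ is \emph{absolutely indecomposable} when $\varepsilon(V)=1$.

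Define $F_\alpha(q)$ for nonzero $\alpha\in\ZZ_{\ge0}^I$ by the identity
\begin{equation}\label{eq:F}
\sum_{\alpha}\sum_{k\ge1}\frac{F_\alpha(q^k)}{k}X^{k\alpha}
=\sum_{V}\sum_{k\ge1}\frac{X^{k[V]}}{k\,(q^{k\varepsilon(V)}-1)},
\end{equation}
where $V$ runs over the isomorphism classes of indecomposables. Each $F_\alpha$ is a rational function of $q$ (Lemma~\ref{le:hua}). Let $D(\alpha)=\{d_i:\alpha_i\ne0\}$ and set
\[
h(\alpha)=\gcd\big(\lcm D(\alpha),\ d_i\alpha_i\ (i\in I)\big),\qquad
A_\alpha(q)=(q^{h(\alpha)}-1)F_\alpha(q).
\]

\begin{proposition}\label{pr:count}
If $h(\alpha)=1$, then $A_\alpha(q)$ is the number of isomorphism classes of absolutely indecomposable representations with dimension vector $\alpha$. If $\gcd_i(d_i\alpha_i)=1$, then these are all the indecomposables with dimension vector $\alpha$.
\end{proposition}

When all valuations equal $1$ we always have $h(\alpha)=1$, so $A_\alpha$ is the usual Kac polynomial. In general the factor $q^{h(\alpha)}-1$ cannot be replaced by $q-1$: the simple representation at $i$ already has $F_\alpha=1/(q^{d_i}-1)$.

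Positivity first fails in rank $2$. For one arrow between vertices of valuations $2$ and $3$ we have
\[
A_{(1,1)}(q)=\frac{(q^6-1)(q-1)}{(q^2-1)(q^3-1)}=q^2-q+1.
\]
Our first result settles the question in rank $2$, and in any rank when only two valuations occur.

\begin{theorem}\label{th:two}
Let $Q$ be a connected valued quiver whose set of valuations is $\{b,c\}$. Then $A_\alpha\in\ZZ_{\ge0}[q]$ for all $\alpha$ if and only if $b\mid c$ or $c\mid b$.
\end{theorem}

We now allow any number of valuations. Call a set of positive integers a \emph{chain} if it is totally ordered by divisibility. The main result of the paper is Kac's conjecture for chains.

\begin{theorem}\label{th:main}
Suppose that $D(\alpha)$ is a chain and $h(\alpha)=1$. Then the number of isomorphism classes of absolutely indecomposable representations of $Q$ with dimension vector $\alpha$ is a polynomial in $q$ with nonnegative integer coefficients.
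\end{theorem}

The quiver may be wild and $\alpha$ may be divisible. Both positivity statements are special cases of the next theorem, which we prove in Section~\ref{se:def}.

\begin{theorem}\label{th:general}
Let $e$ be a positive multiple of $h(\alpha)$ such that $D(\alpha)\cup\{e\}$ is a chain. Then $(q^e-1)F_\alpha(q)\in\ZZ_{\ge0}[q]$.
\end{theorem}

\begin{corollary}\label{co:prime}
If all ratios $d_i/d_j$ are integer powers of a single prime, then $A_\alpha\in\ZZ_{\ge0}[q]$ for all $\alpha$.
\end{corollary}

\begin{remark}
Representations of a valued quiver are twisted forms of representations of an ordinary quiver with an automorphism \cite{dd,hub}. The cohomological methods of \cite{cbvdb,hlv,dav} therefore lead to traces of that automorphism in place of dimensions, and these have no evident sign. Our proof uses only commutative algebra. It does not rely on the positivity theorem of \cite{hlv}, which is the case $d_i=1$ of Theorem~\ref{th:main}.
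\end{remark}

In the other direction we have the following obstruction, proved in Section~\ref{se:thin}.

\begin{proposition}\label{pr:nec}
If $A_\alpha\in\ZZ_{\ge0}[q]$ for all $\alpha$, then every connected full subquiver of $Q$ has a vertex whose valuation divides all valuations of that subquiver.
\end{proposition}

\begin{conjecture}\label{conj}
The converse of Proposition~\ref{pr:nec} holds.
\end{conjecture}

Theorem~\ref{th:two} and Corollary~\ref{co:prime} prove Conjecture~\ref{conj} for the quivers they cover. We do not prove it in general. For instance, we leave open the path with valuations $2,1,3$, and the polynomials $A_\alpha$ with $D(\alpha)=\{1,6,30\}$ and $h(\alpha)=5$.

The proof combines several known techniques. We start from Hua's formula \cite{hua} and realize it as a Hilbert series using the filtration of Feigin and Stoyanovsky \cite{fs} (see also \cite{aks}). The arrows are encoded by weighted homogeneous polynomials, as for quiver Hecke algebras \cite{rou}. Deducing positivity from the freeness of an algebra of symmetric functions is an idea of Efimov \cite{efi}, whose theorem Mozgovoy \cite{moz} applied to Kac polynomials of quivers with a loop at each vertex. Systems of parameters of prescribed degrees were used by Haiman \cite{hai} for rational $q$-Catalan numbers. The chain condition lets us build all the arrow polynomials from a single tower of polynomial maps, and the coefficients of this tower are what make the required system of parameters exist.

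The condition in Theorem~\ref{th:two} also appears in a conjecture of Lee, Li, Rupel and Zelevinsky \cite{llrz} on rank $2$ quantum greedy elements; see the recent preprint of Tang \cite{tang}. Kac theory for ramified species is studied by Fei in \cite{fei}.

\section{Definitions and Notation}\label{se:def}

For partitions $\lambda,\mu$ put $\langle\lambda,\mu\rangle=\sum_{u,u'}\min(\lambda_u,\mu_{u'})$. If $\lambda$ has $m_k$ parts equal to $k$, put $b_\lambda(v)=\prod_k\prod_{j=1}^{m_k}(1-v^j)$. For a family of partitions $\bl=(\lambda^i)_{i\in I}$ write $|\bl|=(|\lambda^i|)_{i\in I}$. Define
\begin{equation}\label{eq:Z}
Z=\sum_{\bl}\frac{\prod_{i\to j}q^{\lcm(d_i,d_j)\langle\lambda^i,\lambda^j\rangle}}
{\prod_{i}q^{d_i\langle\lambda^i,\lambda^i\rangle}\,b_{\lambda^i}(q^{-d_i})}\,X^{|\bl|}\ \in\QQ(q)[[X]].
\end{equation}
Here and below, a product over $i\to j$ has one factor for each arrow. The following is the valued form of Hua's formula. We include its proof in Section~\ref{se:count}.

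\begin{lemma}\label{le:hua}
For each prime power $q$, both sides of \eqref{eq:F} equal $\log Z$. Each $F_\alpha$ is a rational function of $q$ without a pole at $q=0$.
\end{lemma}

We will use the following standard facts (see \cite[Chapters 1--3]{bh}) about finitely generated graded modules over positively graded polynomial $\CC$-algebras. The zero module has infinite depth.
\begin{enumerate}
\item[(C1)] If $0\to M'\to M\to M''\to0$ is exact, then
\begin{align*}
\depth M&\ge\min(\depth M',\depth M''),\\
\depth M''&\ge\min(\depth M,\depth M'-1).
\end{align*}
\item[(C2)] Every nonzero submodule of $M$ has dimension at least $\depth M$.
\item[(C3)] Depth and dimension are unchanged by restriction to a graded subalgebra over which $M$ is still finitely generated.
\item[(C4)] Over a polynomial ring in $n$ variables, $M$ is free if and only if $\depth M\ge n$.
\item[(C5)] If $\depth M=\dim M=n$, then any $n$ homogeneous elements $\theta_k$ of positive degree with $\dim_\CC M/(\theta)M<\infty$ form a regular sequence on $M$.
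\end{enumerate}

In the rest of this section, and in Sections~\ref{se:free} and~\ref{se:hsop}, the valuations of $Q$ form a chain with largest element $\ell$. Since $Z$ does not depend on the orientation, we assume that $d_i\mid d_j$ for each arrow $i\to j$. Fix a chain
\begin{equation}\label{eq:chain}
1=e_0\mid e_1\mid\cdots\mid e_r=\ell
\end{equation}
which contains all valuations and whose ratios $p_k=e_k/e_{k-1}$ are primes. Define $k(i)$ by $d_i=e_{k(i)}$. Let $P=\CC[c_1,\ldots,c_r]$ with $\deg c_k=e_k-e_{k-1}$, and put
\[
f_k(t)=t^{p_k}+c_kt,\qquad f_{j,k}=f_k\circ\cdots\circ f_{j+1},\qquad f_{k,k}(t)=t.
\]
To an arrow $i\to j$ we attach the polynomial
\[
\rho_{ij}(t,t')=f_{k(i),k(j)}(t)-t'.
\]
If $\deg t=d_i$ and $\deg t'=d_j$, it is homogeneous of degree $d_j=\lcm(d_i,d_j)$.

Given $\alpha\ne0$, choose a set $J=\bigsqcup_iJ_i$ with $|J_i|=\alpha_i$, and call $i$ the \emph{color} of the elements of $J_i$. Let $R_J=P[t_s:s\in J]$, where $\deg t_s=d_i$ for $s\in J_i$. Let $G$ be the group of color-preserving permutations of $J$ and let $\Lambda_\alpha=R_J^G$. The \emph{height} of $s\in J_i$ is
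\[
x_s=f_{k(i),r}(t_s).
\]
It has degree $\ell$. We write $x=\frac1{|J|}\sum_sx_s\in\Lambda_\alpha$ for the mean height.

For $B\subset J$ put $B_i=B\cap J_i$ and
\[
\kappa_B=\frac{\prod_i\prod_{\{s,s'\}\subset B_i}(t_s-t_{s'})^2}
{\prod_{i\to j}\prod_{s\in B_i,\,s'\in B_j}\rho_{ij}(t_s,t_{s'})},
\]
where $\{s,s'\}$ runs over two-element subsets. For a set partition $\pi$ of $J$ put $\kappa_\pi=\prod_{B\in\pi}\kappa_B$, and let $|\pi|$ be its number of blocks. Our main objects are
\[
M_J^m=\sum_{|\pi|\ge m}R_J\,\kappa_\pi\quad(m\ge1),\qquad N_J=M_J^1/M_J^2,\qquad L_\alpha=N_J^G.
\]
The sums are taken in the fraction field of $R_J$. Thus $L_\alpha$ is a finitely generated graded $\Lambda_\alpha$-module. For any such module $M$ we use the normalized Hilbert series
\[
H(M)=\prod_{k=1}^r(1-v^{\deg c_k})\cdot\sum_n\dim_\CC(M_n)\,v^n.
\]

Theorem~\ref{th:general} rests on the following two results, proved in Sections~\ref{se:free} and~\ref{se:hsop}.

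\begin{theorem}\label{th:free}
For every $\alpha\ne0$ the following hold.
\begin{enumerate}
\item All heights $x_s$ agree on the support of $N_J$.
\item $L_\alpha$ is a free $P[x]$-module of finite rank.
\item $F_\alpha(v^{-1})=v^{\sum_id_i\alpha_i}H(L_\alpha)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:hsop}
Suppose that $L_\alpha\ne0$, that $\ell\in D(\alpha)$, and that $e$ is a member of \eqref{eq:chain} divisible by $h(\alpha)$. Then there are homogeneous $\theta_0,\theta_1,\ldots,\theta_r\in\Lambda_\alpha$ of degrees $e,\deg c_1,\ldots,\deg c_r$ such that $L_\alpha/(\theta)L_\alpha$ is finite-dimensional.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:general}]
We may replace $Q$ by the support of $\alpha$, so that $\ell\in D(\alpha)$. If $\ell\mid e$, the statement for $e$ follows from the statement for $\ell$, so we may assume that $e\mid\ell$. Choose \eqref{eq:chain} to contain $e$. If $L_\alpha=0$ then $F_\alpha=0$. Otherwise $L_\alpha$ has depth and dimension $r+1$ by Theorem~\ref{th:free}(2). By (C5), the elements given by Theorem~\ref{th:hsop} form a regular sequence on $L_\alpha$. Hence $(1-v^e)H(L_\alpha)$ is the ordinary Hilbert series of the finite-dimensional space $L_\alpha/(\theta)L_\alpha$. By Theorem~\ref{th:free}(3) we get $(q^e-1)F_\alpha\in\ZZ_{\ge0}[q^{\pm1}]$, and Lemma~\ref{le:hua} excludes negative powers of $q$.
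\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $e=1$ in Theorem~\ref{th:general} and apply Proposition~\ref{pr:count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:two} and Corollary~\ref{co:prime}]
If $D(\alpha)$ is a chain, then
\[
\min D(\alpha)\mid h(\alpha)\mid\max D(\alpha).
\]
So $D(\alpha)\cup\{h(\alpha)\}$ is again a chain when $D(\alpha)$ has at most two elements, and also when $\max D(\alpha)/\min D(\alpha)$ is a prime power. In these cases Theorem~\ref{th:general} applies with $e=h(\alpha)$. The necessity in Theorem~\ref{th:two} is Proposition~\ref{pr:nec} applied to $Q$ itself.
\end{proof}

\section{Examples}

\subsection{Subspaces of a Finite Field}
Let $Q$ be a single arrow from a vertex of valuation $1$ to a vertex of valuation $\ell$, and let $\alpha=(a,1)$ with $1\le a\le\ell$. The indecomposables are the injective maps $\FF_q^a\to\FF_{q^\ell}$. Their endomorphism rings are subfields of $\FF_{q^\ell}$, so $F_\alpha=\sum_V1/|\Aut V|$. This gives
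\[
A_{(a,1)}(q)=\frac{q^{\gcd(a,\ell)}-1}{q^\ell-1}\binom{\ell}{a}_q.
\]
For these dimension vectors Theorem~\ref{th:two} is a theorem of Andrews \cite{and}. When $\gcd(a,\ell)=1$ it is the positivity of the rational $q$-Catalan numbers \cite{hai}.

The example also shows why we keep the variables $c_k$. Take $\ell=12$, $a=5$ and a primitive cube root of unity $\omega$. Consider the point where all $c_k$ are $0$, the variables of the first color are $\sqrt{-1},-\sqrt{-1},1,\omega,\omega^2$, and the remaining variable is $1$. All heights equal $1$, yet every element of $\Lambda_\alpha$ of degree $1$ vanishes there. So Theorem~\ref{th:free}(1) does not allow us simply to take $\theta_k=c_k$ in Theorem~\ref{th:hsop}.

\subsection{Type $B_2$}
Take $\ell=2$ and $\alpha=(2,1)$ in the previous example. Write $c=c_1$, name the variables $t_1,t_2,y$, and put $\rho_s=t_s^2+ct_s-y$. Then
\[
\kappa_J=\frac{(t_1-t_2)^2}{\rho_1\rho_2},\qquad M_J^2=R_J\rho_1^{-1}+R_J\rho_2^{-1}.
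\]
Multiplication by $\rho_1\rho_2$ identifies $N_J$ with the ideal generated by $(t_1-t_2)^2$ in
\[
R_J/(\rho_1,\rho_2)=\CC[c,t_1,t_2]\big/\big((t_1-t_2)(t_1+t_2+c)\big).
\]
Hence $N_J=\CC[t_1,t_2]\kappa_J$, on which $c$ acts as $-t_1-t_2$ and $y$ as $-t_1t_2$. So $L_\alpha$ is free over $\CC[c,y]$ on one generator of degree $-2$, and Theorem~\ref{th:free} gives $F_\alpha=1/(q^2-1)$. This agrees with the formula above.

\subsection{Thin Dimension Vectors}\label{se:thin}
Here the valuations are arbitrary.

\begin{proof}[Proof of Proposition~\ref{pr:nec}]
Let $\alpha$ be the indicator vector of the vertex set $J$ of a connected full subquiver. Then $h=h(\alpha)$ is the greatest common divisor of the valuations on $J$. For a set partition $\pi$ of $J$, let $w(\pi)$ be the sum of $\lcm(d_i,d_j)$ over the arrows $i\to j$ with both ends in one block. By Lemma~\ref{le:hua},
\[
F_\alpha=\frac{\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\,q^{w(\pi)}}{\prod_{i\in J}(q^{d_i}-1)}.
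\]
Suppose that no valuation on $J$ equals $h$. Then they are all at least $2h$. By connectedness, $w(\pi)\le w(\{J\})-2h$ whenever $|\pi|\ge2$. So for some $n$ the expansion of $A_\alpha$ at infinity is $q^n\big(1-q^{-h}+O(q^{-2h})\big)$, which has a negative coefficient.
\end{proof}

For the path with valuations $2,6,3$ this gives $A_{(1,1,1)}=q^2-q+1$. Thus in Theorem~\ref{th:main} it is not enough to assume that the valuations at the two ends of each arrow divide one another.

\section{Proof of Proposition~\ref{pr:count}}\label{se:count}

In this section the valuations are arbitrary. The arguments follow \cite{hua} and \cite{kac}.

\begin{proof}[Proof of Lemma~\ref{le:hua}]
Let $\Nil V$ be the set of nilpotent endomorphisms of $V$. We compute in two ways the sum
\[
Z'=\sum_V\frac{|\Nil V|}{|\Aut V|}X^{[V]}
\]
over all isomorphism classes of representations.

The coefficient of $X^\alpha$ in $Z'$ is the number of pairs consisting of a representation on $(K_i^{\alpha_i})_i$ and a nilpotent endomorphism $(\phi_i)_i$, divided by $\prod_i|GL_{\alpha_i}(K_i)|$. Let $\phi_i$ have Jordan type $\lambda^i$. Its centralizer in $GL_{\alpha_i}(K_i)$ has order $q^{d_i\langle\lambda^i,\lambda^i\rangle}b_{\lambda^i}(q^{-d_i})$ by \cite[II, (1.6)]{mac}. For an arrow $i\to j$ put $\delta=\gcd(d_i,d_j)$. Over $K_i\cap K_j=\FF_{q^\delta}$ each Jordan block of $\phi_i$ is repeated $d_i/\delta$ times, and similarly for $\phi_j$. So the maps intertwining $\phi_i$ and $\phi_j$ form an $\FF_{q^\delta}$-space of dimension $d_id_j\delta^{-2}\langle\lambda^i,\lambda^j\rangle$. Summing over Jordan types gives $Z'=Z$.

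Now write $V=\bigoplus_kV_k^{m_k}$ with the $V_k$ indecomposable and pairwise nonisomorphic. An endomorphism of $V$ is nilpotent, or invertible, exactly when its image in the semisimple quotient $\prod_k\operatorname{Mat}_{m_k}(\FF_{q^{\varepsilon(V_k)}})$ is. There are $u^{m^2-m}$ nilpotent $m\times m$ matrices over $\FF_u$ by \cite{fh}, and Euler's identity gives
\[
\sum_{m\ge0}\frac{u^{m^2-m}}{|GL_m(\FF_u)|}\,y^m=\prod_{j\ge1}\frac1{1-u^{-j}y}=\exp\sum_{k\ge1}\frac{y^k}{k(u^k-1)}.
\]
By the Krull--Schmidt theorem, $\log Z'$ is the right side of \eqref{eq:F}.

It follows by induction on $\alpha$ that $F_\alpha$ is a rational function. For $q=2^n$, the right side of \eqref{eq:F} shows that the $2$-adic order of the coefficient of $X^\alpha$ in $\log Z$ is bounded below independently of $n$. So this coefficient has no pole at $q=0$, and by induction neither does $F_\alpha$.
\end{proof}

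\begin{proof}[Proof of Proposition~\ref{pr:count}]
Replace $Q$ by the support of $\alpha$ and let $\ell=\lcm D(\alpha)$. If $V$ is indecomposable, the residue field of $\End(V)$ lifts to an $\FF_q$-subalgebra by Wedderburn's principal theorem. Each $V_i$ is a vector space over this field, so
\begin{equation}\label{eq:eps}
\varepsilon(V)\mid d_i[V]_i\quad\text{for all }i.
\end{equation}
This proves the second assertion.

Let $n_{\beta,\varepsilon}(q)$ be the number of classes of indecomposables $V$ with $[V]=\beta$ and $\varepsilon(V)=\varepsilon$. If $m$ is prime to $\ell$, then each $K_i\otimes_{\FF_q}\FF_{q^m}$ is a field, so extension of scalars gives representations of the same valued quiver over $\FF_{q^m}$. By Galois descent, the Galois orbits of size $\varepsilon$ of absolutely indecomposables over $\FF_{q^m}$ correspond, by taking direct sums, to the indecomposables $V$ over $\FF_q$ with $\varepsilon(V)=\varepsilon$, for each $\varepsilon\mid m$. Hence
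\[
n_{\beta,1}(q^m)=\sum_{\varepsilon\mid m}\varepsilon\, n_{\varepsilon\beta,\varepsilon}(q).
\]
Suppose that $h(\alpha)=1$ and that a pair $(V,k)$ contributes to $X^\alpha$ in \eqref{eq:F}. By \eqref{eq:eps}, the integer $m=k\varepsilon(V)$ divides every $d_i\alpha_i$. So $m$ is prime to $\ell$ and divides $\alpha$. Conversely, every $m$ dividing $\alpha$ is prime to $\ell$. Comparing the coefficients of $X^\alpha$ in \eqref{eq:F} now gives
\[
\sum_{m\mid\alpha}\frac{F_{\alpha/m}(q^m)}m
=\sum_{m\mid\alpha}\sum_{\varepsilon\mid m}\frac{\varepsilon\, n_{\varepsilon\alpha/m,\varepsilon}(q)}{m(q^m-1)}
=\sum_{m\mid\alpha}\frac{n_{\alpha/m,1}(q^m)}{m(q^m-1)}.
\]
Since $h(\alpha/m)=1$ as well, induction yields $(q-1)F_\alpha=n_{\alpha,1}$.
\end{proof}

\section{Proof of Theorem~\ref{th:free}}\label{se:free}

We first compute the Hilbert series of $S_\alpha=(M_J^1)^G$. For $|\bl|=\alpha$, take a variable $y_{iu}$ of degree $d_i$ for each part $\lambda^i_u$. Let $\Lambda_\bl\subset P[y]$ consist of the polynomials invariant under permuting variables that belong to equal parts of the same color. Divide each $J_i$ into \emph{strings} of sizes $\lambda^i_u$, and let $\varphi_\bl$ be the substitution which sends $t_s$ to $y_{iu}$ for $s$ in the $u$-th string of $J_i$. It makes $\Lambda_\bl$ a finitely generated $\Lambda_\alpha$-module. Since $Q$ has no loops, $\varphi_\bl$ kills no $\rho_{ij}(t_s,t_{s'})$, so it is defined on $S_\alpha$. Put
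\[
\kappa_\bl=\frac{\prod_i\prod_{u<u'}(y_{iu}-y_{iu'})^{2\min(\lambda^i_u,\lambda^i_{u'})}}
{\prod_{i\to j}\prod_{u,u'}\rho_{ij}(y_{iu},y_{ju'})^{\min(\lambda^i_u,\lambda^j_{u'})}}.
\]

\begin{lemma}\label{le:filt}
The graded $\Lambda_\alpha$-module $S_\alpha$ has a finite filtration whose quotients are the modules $\kappa_\bl\Lambda_\bl$ with $|\bl|=\alpha$, each occurring once.
\end{lemma}

\begin{proof}
We adapt the argument of \cite{fs}. Order partitions lexicographically, and order the families $\bl$ lexicographically with respect to some order on $I$. Let $S(\bl)\subset S_\alpha$ be the common kernel of the $\varphi_\bm$ with $\bm>\bl$. For the smallest $\bl$ all parts are $1$ and $\varphi_\bl$ is injective. So it suffices to prove that $\varphi_\bl(S(\bl))=\kappa_\bl\Lambda_\bl$.

Let $F\in S(\bl)$. We have $\varphi_\bl(\kappa_\pi)=0$ unless each block of $\pi$ meets each string at most once. In that case two strings of sizes $a$ and $b$ meet at most $\min(a,b)$ common blocks. Therefore $\varphi_\bl(F)$ becomes a polynomial after multiplication by the denominator of $\kappa_\bl$.

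Next let $\Delta$ be the denominator of $\kappa_J$, so that $\Delta F\in\Lambda_\alpha$. Fix two strings of the same color, of sizes $a\ge b$, with variables $y$ and $y'$. Performing the substitution on all other strings turns $\Delta F$ into a polynomial $E(t_1,\ldots,t_{a+b})$ which is symmetric in the remaining variables. Replacing the parts $a,b$ by $a+1,1,\ldots,1$ increases $\bl$, so $E$ vanishes when $t_1=\cdots=t_{a+1}=y$. Differentiating in $y$ and using symmetry, we see that $\partial E/\partial t_{a+1}$ vanishes there too. Thus $E(y,\ldots,y,t_{a+1},\ldots,t_{a+b})$ is divisible by $(y-t_{a+1})^2$, and by symmetry it is divisible by $\prod_{k=1}^b(y-t_{a+k})^2$. So $(y-y')^{2b}$ divides $\varphi_\bl(\Delta F)$. Since $y-y'$ is prime to $\varphi_\bl(\Delta)$, we conclude that $\varphi_\bl(F)\in\kappa_\bl P[y]$. Both $\varphi_\bl(F)$ and $\kappa_\bl$ are invariant under permuting strings of equal size and color, so $\varphi_\bl(F)\in\kappa_\bl\Lambda_\bl$.

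For the reverse inclusion, choose $\pi=\{B^1,B^2,\ldots\}$ so that $|B^k\cap J_i|$ is the length of the $k$-th column of $\lambda^i$. Let $g_k\in R_{B^k}$ be symmetric in each color, and put
\[
F=\sum_{w\in G}w\Big(\kappa_\pi\prod_kg_k\Big)\in S_\alpha.
\]
A summand survives $\varphi_\bm$ only if each string of $\bm$ meets each block $wB^k$ at most once. For each $i$ these intersections then form a zero-one matrix whose row sums are the parts of $\mu^i$ and whose column sums are the column lengths of $\lambda^i$. Such a matrix exists only if $\lambda^i$ dominates $\mu^i$. So $F\in S(\bl)$. For $\bm=\bl$ the only such matrix is the Young diagram of $\lambda^i$. Hence $\varphi_\bl(F)$ is a positive integer multiple of
\[
\kappa_\bl\prod_kg_k\big(y_{iu}:\lambda^i_u\ge k\big).
\]
The products $\prod_kg_k$ span a $P$-subalgebra of $\Lambda_\bl$. It contains the power sums of $\{y_{iu}:\lambda^i_u\ge k\}$ for all $i$ and $k$, and therefore those of $\{y_{iu}:\lambda^i_u=k\}$. So it is all of $\Lambda_\bl$.
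\end{proof}

Each $\Lambda_\bl$ is a polynomial ring over $P$ in at least one variable. By (C1) and (C3),
\begin{equation}\label{eq:depthS}
\depth S_\alpha\ge r+1.
\end{equation}
Moreover $H(\Lambda_\bl)=\prod_ib_{\lambda^i}(v^{d_i})^{-1}$ and
\[
\deg\kappa_\bl=\sum_id_i\big(\langle\lambda^i,\lambda^i\rangle-\alpha_i\big)-\sum_{i\to j}d_j\langle\lambda^i,\lambda^j\rangle.
\]
Comparison with \eqref{eq:Z} gives
\begin{equation}\label{eq:ZS}
Z\big|_{q=v^{-1}}=1+\sum_{\alpha\ne0}v^{\sum_id_i\alpha_i}H(S_\alpha)X^\alpha.
\end{equation}

We now show that passing from $S_\alpha$ to $L_\alpha$ corresponds to passing from $Z$ to $F_\alpha$. Multiplication of rational functions induces a $G$-equivariant surjection of $R_J$-modules
\[
\sigma_m:\ T^m_J=\bigoplus_{|\pi|=m}\ \bigotimes_{B\in\pi}N_B\longrightarrow M_J^m/M_J^{m+1},
\]
where the tensor products are over $P$. A prime ideal $\pp$ of $R_J$ determines a set partition $\pi(\pp)$ of $J$, in which $s$ and $s'$ share a block when $x_s-x_{s'}\in\pp$.

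\begin{lemma}\label{le:local}
If $|\pi(\pp)|\ge2$, then $(N_J)_\pp=0$. For every $m$, the kernel of $\sigma_m$ has dimension less than $r+m$.
\end{lemma}

\begin{proof}
If $s$ and $s'$ have the same color, then $t_s-t_{s'}$ divides $x_s-x_{s'}$. If $s\in J_i$, $s'\in J_j$ and there is an arrow $i\to j$, then $\rho_{ij}(t_s,t_{s'})$ divides $x_s-x_{s'}$, because $f_{k(i),r}=f_{k(j),r}\circ f_{k(i),k(j)}$. So all such factors joining different blocks of $\pi_0=\pi(\pp)$ are units at $\pp$. Up to a unit, we may therefore replace any $\pi$ in $\kappa_\pi$ by its common refinement with $\pi_0$. This gives
\begin{equation}\label{eq:loc}
(M_J^n)_\pp=\sum_{\pi\text{ refines }\pi_0,\ |\pi|\ge n}(R_J)_\pp\,\kappa_\pi.
\end{equation}
If $|\pi_0|\ge2$, the right side is the same for $n=1$ and $n=2$. This proves the first assertion.

By the first assertion applied to each block, the summand of $T_J^m$ indexed by $\pi$ vanishes at $\pp$ unless $\pi$ refines $\pi_0$. In particular $|\pi_0|\le m$ on the support of $T_J^m$. Suppose that $|\pi_0|=m$ and $\pp\cap P=0$. Only the summand indexed by $\pi_0$ can survive at $\pp$, and by \eqref{eq:loc}
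\[
(M_J^m)_\pp=\Big(\prod_{B\in\pi_0}M_B^1\Big)_\pp,\qquad
(M_J^{m+1})_\pp=\sum_{B\in\pi_0}\Big(M_B^2\prod_{B'\ne B}M_{B'}^1\Big)_\pp.
\]
Different blocks involve disjoint sets of variables. So the multiplication map $\bigotimes_BM_B^1\to\prod_BM_B^1$ is an isomorphism over the fraction field of $P$, and hence at $\pp$. It follows that $\sigma_m$ is an isomorphism at $\pp$.

Thus any $\pp$ in the support of $\ker\sigma_m$ has either $|\pi_0|<m$, or $|\pi_0|=m$ and $\pp\cap P\ne0$. The ring $R_J/\pp$ is integral over the subring generated by the image of $P$ and $|\pi_0|$ heights. In both cases its dimension is less than $r+m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:free}]
Part (1) is contained in Lemma~\ref{le:local}. It shows that each $x_s-x$ acts nilpotently on $N_J$. Since $t_s$ is integral over $P[x_s]$, the modules $N_J$ and $L_\alpha$ are finitely generated over $P[x]$.

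We prove (2) by induction on $|J|$. Taking $G$-invariants is exact, and grouping set partitions into $G$-orbits gives
\begin{equation}\label{eq:sym}
(T_J^m)^G\cong\Big(\bigoplus_{\beta_1+\cdots+\beta_m=\alpha}L_{\beta_1}\otimes_P\cdots\otimes_PL_{\beta_m}\Big)^{\mathfrak S_m},
\end{equation}
where all $\beta_k$ are nonzero and $\mathfrak S_m$ permutes the factors. Let $m\ge2$. By induction, each tensor product in \eqref{eq:sym} is free of finite rank over the polynomial ring generated by $P$ and the $m$ mean heights. The ring $\Lambda_{\beta_1}\otimes_P\cdots\otimes_P\Lambda_{\beta_m}$ is finite over $\Lambda_\alpha$. So by (C3) each tensor product has depth at least $r+m$ over $\Lambda_\alpha$, and the same holds for the direct summand $(T_J^m)^G$ of their sum. By (C2) and Lemma~\ref{le:local}, its submodule $(\ker\sigma_m)^G$ is zero. Therefore
\begin{equation}\label{eq:gr}
(M_J^m/M_J^{m+1})^G\cong(T_J^m)^G.
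\end{equation}
Since $M_J^m=0$ for $m>|J|$, it follows from (C1) that $(M_J^2)^G$ has depth at least $r+2$. Now apply (C1) and \eqref{eq:depthS} to
\[
0\longrightarrow(M_J^2)^G\longrightarrow S_\alpha\longrightarrow L_\alpha\longrightarrow0.
\]
We obtain $\depth L_\alpha\ge r+1$, so $L_\alpha$ is free over $P[x]$ by (C3) and (C4).

Finally, \eqref{eq:gr} also holds for $m=1$, and \eqref{eq:sym} is the component of multidegree $\alpha$ in $\Sym_P^m(\bigoplus_\beta L_\beta)$. Each $L_\beta$ is a graded free $P$-module, so in $\QQ((v))[[X]]$ we have
\[
1+\sum_{\alpha\ne0}H(S_\alpha)X^\alpha=\exp\Big(\sum_{\alpha\ne0}\sum_{k\ge1}\frac{H(L_\alpha)(v^k)}{k}X^{k\alpha}\Big).
\]
Substitute $v^{d_i}X_i$ for $X_i$. Then \eqref{eq:ZS} and Lemma~\ref{le:hua} give (3).
\end{proof}

\section{Proof of Theorem~\ref{th:hsop}}\label{se:hsop}

Let $\xi$ be an indeterminate and let $\Omega$ be an algebraic closure of $\CC(\xi)$.

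\begin{lemma}\label{le:kummer}
Let $f\in\CC[y]$ be a monic polynomial with simple roots and $f(0)=0$. Let $y_1,\ldots,y_N\in\Omega$ be the roots of $f(y)=\xi$. If $n\ge2$ and $z_m^n=y_m$ for each $m$, then $z_1,\ldots,z_N$ are linearly independent over $\CC$.
\end{lemma}

\begin{proof}
By Hensel's lemma, $f(y)-\xi$ splits over $\CC[[\xi]]$. One of its roots has order $1$ in $\xi$ and the others are units. Also $f(y)-\xi$ is irreducible over $\CC(\xi)$. So for each $m$ there is an embedding of $\Omega$ into the field of Puiseux series in $\xi$ under which $y_m$ is the root of order $1$. Then $z_{m'}\in\CC[[\xi]]$ for $m'\ne m$, while $z_m$ has order $1/n$. Hence $z_m$ is not a $\CC$-linear combination of the others.
\end{proof}

Let $Y\subset\Spec\Lambda_\alpha$ be the support of $L_\alpha$, regarded as a complex variety. The grading gives an action of $\CC^*$ on $Y$ whose only fixed point is $0$. By Theorem~\ref{th:free}, the map
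\[
\psi=(c_1,\ldots,c_r,x):Y\to\CC^{r+1}
\]
is finite. For $z\in Y\setminus\{0\}$, let $\Sigma(z)$ be the set of $n\in\{1,\ldots,\ell\}$ such that some homogeneous element of $\Lambda_\alpha$ of degree $n$ is nonzero at $z$. Taking powers shows that
\begin{equation}\label{eq:mult}
n\in\Sigma(z),\quad n\mid n',\quad 1\le n'\le\ell\quad\Longrightarrow\quad n'\in\Sigma(z).
\end{equation}
The sets $Y_\Sigma=\{z\in Y\setminus\{0\}:\Sigma(z)=\Sigma\}$ form a finite partition of $Y\setminus\{0\}$ into locally closed $\CC^*$-stable subsets. Put $a_0=e$ and $a_k=\deg c_k$ for $1\le k\le r$.

\begin{lemma}\label{le:dim}
For each nonempty $Y_\Sigma$ we have $\dim Y_\Sigma\le\#\{0\le k\le r:a_k\in\Sigma\}$.
\end{lemma}

\begin{proof}
Let $W\subset\CC^{r+1}$ be the subspace on which those coordinates $c_1,\ldots,c_r,x$ whose degrees lie outside $\Sigma$ vanish. Then $\psi(Y_\Sigma)\subset W$, so $\dim Y_\Sigma\le\dim W$. If the lemma fails, we must therefore have
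\[
\ell\in\Sigma,\qquad e\notin\Sigma,\qquad\dim Y_\Sigma=\dim W.
\]
Since $\psi$ is finite, it then maps the closure $\overline{Y_\Sigma}$ onto $W$.

Let $j$ be minimal with $e_j\in\Sigma$. By \eqref{eq:mult} we have $j\ge1$ and $e\mid e_{j-1}$, and no divisor of $e_{j-1}$ lies in $\Sigma$. Put $p=p_j$. We will show that
\begin{equation}\label{eq:goal}
\ord_p(d_i\alpha_i)\ge\ord_p(e_j)\quad\text{for all }i\in I.
\end{equation}
Since $e_j$ divides $\ell=\lcm D(\alpha)$, this gives $\ord_ph(\alpha)\ge\ord_p(e_j)$. That is impossible, because $h(\alpha)$ divides $e_{j-1}=e_j/p$.

For $k>j$ the degree of $c_k$ is a multiple of $e_j$, so it lies in $\Sigma$ and $c_k$ is unconstrained on $W$. The critical values of $t^{p_k}+c_kt$ tend to infinity with $c_k$. We can therefore choose complex values of $c_r,c_{r-1},\ldots,c_{j+1}$, in this order, so that $f=f_{j,r}$ has simple roots. Set $c_1=\cdots=c_j=0$. The $\Omega$-point $(c,\xi)$ of $W$ lifts to an $\Omega$-point of $\overline{Y_\Sigma}$, and then to one of $\Spec R_J$. This gives values $t_s\in\Omega$ at which every homogeneous element of $\Lambda_\alpha$ with degree in $\{1,\ldots,\ell\}\setminus\Sigma$ vanishes. By Theorem~\ref{th:free}(1), all heights equal $\xi$.

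If $e_j\mid d_i$, then \eqref{eq:goal} is clear. Otherwise $d_i\mid e_{j-1}$, and we put $n=e_j/d_i$. With our choice of $c$ we have $f_{k(i),j}(t)=t^n$, so $f(t_s^n)=\xi$ for $s\in J_i$. Let $y_1,\ldots,y_N$ be the roots of $f(y)=\xi$. Choose $w_m\in\Omega$ with $w_m^n=y_m$, and a primitive $n$-th root of unity $\zeta$. Every $t_s$ with $s\in J_i$ can be written uniquely as $\zeta^aw_m$ with $0\le a<n$. Define
\[
g_m(T)=\sum_{a=0}^{n-1}\#\{s\in J_i:t_s=\zeta^aw_m\}\,T^a\in\ZZ[T],
\]
so that $\sum_mg_m(1)=\alpha_i$.

Let $1\le b\le\ord_p(n)$ and $u=n/p^b$. The power sum $\sum_{s\in J_i}t_s^u$ has degree $e_j/p^b$, which divides $e_{j-1}$. It therefore vanishes at our point:
\[
\sum_mg_m(\zeta^u)\,w_m^u=0.
\]
Since $(w_m^u)^{p^b}=y_m$, Lemma~\ref{le:kummer} gives $g_m(\zeta^u)=0$ for every $m$. Now $\zeta^u$ has order $p^b$. So $g_m$ is divisible in $\ZZ[T]$ by the product of the cyclotomic polynomials of orders $p,p^2,\ldots,p^{\ord_p(n)}$. Each of these takes the value $p$ at $T=1$. Hence $p^{\ord_p(n)}$ divides every $g_m(1)$, and so it divides $\alpha_i$. This proves \eqref{eq:goal}.
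\end{proof}

We finish with a standard dimension count (compare \cite{bdp}). Let $\Theta$ be the vector space of tuples $(\theta_0,\ldots,\theta_r)$ with $\theta_k\in\Lambda_\alpha$ homogeneous of degree $a_k$. For each nonempty $Y_\Sigma$ consider
\[
\Gamma_\Sigma=\{(z,\theta)\in Y_\Sigma\times\Theta:\theta_0(z)=\cdots=\theta_r(z)=0\}.
\]
Its fiber over $z$ is a linear subspace of $\Theta$ of codimension $\#\{k:a_k\in\Sigma\}$. By Lemma~\ref{le:dim}, $\dim\Gamma_\Sigma\le\dim\Theta$. Every point of a fiber of $\Gamma_\Sigma\to\Theta$ lies on a one-dimensional $\CC^*$-orbit contained in that fiber. So the image of $\Gamma_\Sigma$ has dimension less than $\dim\Theta$. Choose $\theta$ outside these finitely many images. Then $\theta_0,\ldots,\theta_r$ have no common zero on $Y\setminus\{0\}$, so $L_\alpha/(\theta)L_\alpha$ is finite-dimensional. This proves Theorem~\ref{th:hsop}. \qed

\end{document}
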